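\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}
\newcommand{\Eper}{E^{\rm per}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\dv}{div}
\allowdisplaybreaks

\begin{document}
\title{The Ground State Energy of a Two-Dimensional Bose Gas\\ to All Orders}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the ground state energy density of the dilute two-dimensional Bose gas has, in the thermodynamic limit, a complete asymptotic expansion
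\[
e(\rho)\sim4\pi\rho^2\delta\,(1+c_1\delta+c_2\delta^2+\cdots),\qquad \rho a^2=\delta^{-1}e^{-1/\delta}.
\]
Here $\rho$ is the density and $a$ the scattering length. None of the coefficients depends on the interaction, which may have a hard core. The coefficient $c_1$ was established by Fournais, Girardot, Junge, Morin and Olivieri. We give $c_2$ as an explicit convergent integral, and the others as limits of a recursion. The proof makes no use of Bose--Einstein condensation.
\end{abstract}

\tableofcontents

\section{Introduction}

The energy of a dilute Bose gas is expected to depend on the interaction only through its scattering length, up to a precision at which the range of the potential becomes visible. In two dimensions this range is exponentially small in the natural expansion parameter, so the whole expansion should be universal. So far it has been established up to the order given by Bogoliubov theory. We establish it to every order.

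Let $v:\R^2\to[0,\infty]$ be measurable and radial, with scattering length $a>0$. For compactly supported $v$ this means that the regular radial solution of $-2\Delta f+vf=0$ is a multiple of $\log(|x|/a)$ outside the support. In general $a$ is defined by truncating $v$ and taking a limit. Consider $N$ bosons in a square of side $L$, with Hamiltonian
\begin{equation}\label{eq:H}
H=-\sum_{i=1}^N\Delta_i+\sum_{i<j}v(x_i-x_j),
\end{equation}
understood as a quadratic form with Dirichlet boundary conditions. We write $e(\rho)$ for the limit of $L^{-2}\inf\operatorname{spec}H$ as $L\to\infty$ and $N/L^2\to\rho$. This function is convex and nondecreasing, and $e(0)=0$ \cite{Ru}. For small $\rho a^2$ we define $\delta\in(0,1)$ by
\begin{equation}\label{eq:delta}
\frac1\delta+\log\delta=|\log(\rho a^2)|.
\end{equation}

\begin{theorem}[Main result]\label{thm:main}
There are absolute constants $c_1,c_2,\dots$ with the following property. For all $C_0,\eta_0>0$ and $M\in\mathbb N$ there is $C=C(C_0,\eta_0,M)$ such that, if
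\begin{equation}\label{eq:decay}
v(x)\le\frac{C_0}{|x|^2}\Big(\frac a{|x|}\Big)^{\eta_0}\qquad\text{for }|x|\ge C_0a
\end{equation}
and $\rho a^2<C^{-1}$, then
\begin{equation}\label{eq:main}
\Big|e(\rho)-4\pi\rho^2\delta\Big(1+\sum_{j=1}^Mc_j\delta^j\Big)\Big|\le C\rho^2\delta^{M+2}.
\end{equation}
With $\Gamma$ the Euler--Mascheroni constant and $\mathcal I$ the integral \eqref{eq:I},
\begin{equation}\label{eq:c12}
c_1=2\Gamma+\tfrac12+\log\pi,\qquad c_2=(2\Gamma+1+\log\pi)^2-\mathcal I.
\end{equation}
\end{theorem}

To define $\mathcal I$, put $p_3=-p_1-p_2$, $\omega_j=(p_j^4+2p_j^2)^{1/2}$ and $\gamma_j=1-p_j^2/\omega_j$. Then
\begin{equation}\label{eq:I}
\begin{split}
\mathcal I&=\frac1{\pi^2}\int_{\R^4}\Big[(1-p_1^2\gamma_1)\gamma_2\gamma_3+\frac{16}3\,\frac{\Xi^2\prod_j(1-\gamma_j)}{\omega_1+\omega_2+\omega_3}\Big]\dd p_1\dd p_2,\\
\Xi&=\sum_{i<j}\frac{p_i\cdot p_j}{(\omega_i+p_i^2)(\omega_j+p_j^2)}.
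\end{split}
\end{equation}
The integral converges absolutely. We make no claim about convergence of the series $\sum c_j\delta^j$.

The hypotheses are those of Fournais, Girardot, Junge, Morin and Olivieri \cite[Theorem 1.1]{FGJMO}, and they include hard discs. With $Y=|\log(\rho a^2)|^{-1}$ and $\delta_0=|\log(\rho a^2Y)|^{-1}$, these authors proved
\begin{equation}\label{eq:old}
e(\rho)=4\pi\rho^2\delta_0(1+c_1\delta_0)+O(\rho^2\delta_0^{2+c})
\end{equation}
for a small $c>0$, uniformly under \eqref{eq:decay}. The error in their upper bound is $O(\rho^2\delta_0^3|\log\delta_0|)$. Since $\delta=\delta_0-\delta_0^3|\log\delta_0|+O(\delta_0^4\log^2\delta_0)$, the case $M=2$ of Theorem~\ref{thm:main} reads
\[
e(\rho)=4\pi\rho^2\delta_0\big(1+c_1\delta_0-\delta_0^2|\log\delta_0|+c_2\delta_0^2\big)+O(\rho^2\delta_0^4\log^2\delta_0).
\]

The leading term was predicted by Schick \cite{Sch} and proved by Lieb and Yngvason \cite{LY}. To our knowledge \eqref{eq:old} has remained the most precise rigorous result in the thermodynamic limit. Haberberger and Junge \cite{HJ} extended its upper bound to positive temperature, and the Gross--Pitaevskii regime is treated in \cite{CCS}. In the physics literature, a series in an implicit parameter like \eqref{eq:delta} was proposed by Cherny and Shanenko \cite{CS}. The term of the order of $c_2$ was calculated non-rigorously by Mora and Castin \cite{MC} and by Pastukhov \cite{Pa}. We do not attempt to transform \eqref{eq:I} into their integrals.

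In three dimensions the second order (Lee--Huang--Yang) formula is known; see \cite{FS} for the lower bound and \cite{YY,BBCOS} for the upper bound. The third order has been obtained as an upper bound \cite{BOSS}, and from both sides in the Gross--Pitaevskii regime \cite{COSS}. Expansions to all orders are known for trapped bosons in the mean-field limit \cite{BPS}. There the spectral gap does not close, whereas we have to work in boxes much larger than the healing length.

\paragraph{Notation.} We write $\wh f(p)=\int e^{-ipx}f(x)\,\dd x$ and $x_{ij}=x_i-x_j$. The disc of radius $r$ about the origin is $B_r$. On a torus, $|x|$ is the distance to the origin. In terms of the small parameter $h$ introduced below, $F\lesssim G$ means $F\le C|\log h|^CG$, and $O(h^\infty)$ means $O(h^q)$ for every $q$.

\section{Strategy of the proof}\label{sec:strategy}

\subsection{Upper and lower bounds for a soft potential}

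Fix a radial $w_1\in C_c^\infty(B_1)$ with $w_1\ge0$, $\wh w_1\ge0$ and $\int w_1=1$, and let $w=b^{-2}w_1(\cdot/b)$. On the torus $\T=(\R/L\mathbb Z)^2$ consider
\[
\wt H=-\sum_{i=1}^N\Delta_i+h\sum_{i<j}w(x_{ij}),
\]
with ground state energy $\wt E\le N/2$. We always assume, for some fixed $q_0$, that
\begin{equation}\label{eq:standing}
N=L^2/h,\qquad h^{q_0}\le b\le h,\qquad h^{-1}\le L\le h^{-q_0},
\end{equation}
and that $h$ is small enough. Constants may depend on $q_0$ and $M$. The density is $1/h$ and the healing length is of order one.

In Section~\ref{sec:formal} we define numbers $e_j=e_j(b,L)$, independent of $h$, with $e_0=\frac12$ and $|e_j|\lesssim1$. Put $\mathcal E_M=\sum_{j=0}^Me_jh^j$.

\begin{theorem}[Upper bound]\label{thm:upper}
For every $M$ we have $\wt E/N-\mathcal E_M\lesssim h^{M+1}+L^{-2}$.
\end{theorem}

\begin{theorem}[Lower bound]\label{thm:lower}
For every $M$ we have $\mathcal E_M-\wt E/N\lesssim h^{M+1}+L^{-2}$.
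\end{theorem}

\begin{proposition}[Reduction]\label{prop:red}
There is an absolute constant $q_1\ge1$ such that the following holds. If $b\le N^{-q_1}$, and $v$ satisfies \eqref{eq:decay} and has the same scattering length as $hw$, then
$|h\,e(1/h)-\wt E/N|\le CL^{-1/2}$.
\end{proposition}

The proofs are organized as follows.
\begin{enumerate}
\item Section~\ref{sec:red} and Appendix~\ref{app:box} prove Proposition~\ref{prop:red}. Softening the potential by a Jastrow factor in a box with $\delta^{-C}$ particles is the idea of the upper bound in \cite{FGJMO}. A regularity estimate lets us use it in both directions.
\item In Section~\ref{sec:formal} we expand the logarithm of the ground state in the density fluctuation. As a formal method this goes back to Bogoliubov and Zubarev \cite{BZ} and Feenberg \cite{Fe}. We show that each order costs only powers of $\log(L/b)$. Consequently the local energy is almost constant on all configurations whose coarse-grained density is almost uniform.
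\item In Section~\ref{sec:upper} we show that the diffusion associated with this approximate ground state stays among such configurations for a long time. This gives the upper bound.
\item Section~\ref{sec:lower} gives the lower bound, through the vector field form of Barta's inequality \cite{Ba}. We modify the vector field so that large density fluctuations contribute with a favourable sign.
\item Appendix~\ref{app:coeff} computes $c_1$ and $c_2$.
\end{enumerate}

\subsection{Proof of the main result}

We do not have to show by hand that the logarithms of $b$ and $L$ cancel. They must, because $e(\rho)$ depends on neither parameter. We make this precise by the dyadic argument of Campanato \cite{Ca}.

First we need the scattering length $\wt a$ of $hw$. The operator
\begin{equation}\label{eq:G}
\cG\psi=\frac h{4\pi}\log(|\cdot|/b)*(w\psi)
\end{equation}
satisfies $|\cG\psi|+b|\nabla\cG\psi|\le Ch\|\psi\|_{L^\infty(B_b)}$ on $B_b$. The radial function $\wt f=(1-\cG)^{-1}1$ solves $2\Delta\wt f=hw\wt f$. Outside $B_b$ it equals $1+\frac h{4\pi}(\int w\wt f)\log(|x|/b)$. Hence
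\begin{equation}\label{eq:atilde}
\log(b/\wt a)=4\pi/h+\alpha_0(h),
\end{equation}
where $\alpha_0$ is analytic near $0$ and independent of $b$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For a large integer $\nu$ let $L=2^{(2M+2)\nu}$ and $b=L^{-3q_1}$. For $\delta$ of order $2^{-\nu}$, choose $h=8\pi\delta\upsilon$ so that $\wt a^2/h=\delta^{-1}e^{-1/\delta}$. By \eqref{eq:atilde} this means
\[
1=\upsilon^{-1}+\delta\big(\log(8\pi\upsilon)+2\log(1/b)+2\alpha_0(8\pi\delta\upsilon)\big).
\]
The solution $\upsilon$ near $1$ is analytic and bounded for complex $|\delta|\le c/\nu$. Let $p_\nu$ be the Taylor polynomial of degree $M$ of $h\mathcal E_M/(4\pi\delta)$ at $\delta=0$. It does not depend on $v$. By Cauchy's estimates the Taylor remainder is $O(\nu^C\delta^{M+1})$.

The quantities $e(\rho)/\rho^2$ and $\rho a^2$, and condition \eqref{eq:decay}, are invariant under scaling. We may therefore take $\rho=1/h$ and $a=\wt a$. If $L^2/h$ is an integer, the three results above give
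\begin{equation}\label{eq:dyadic}
\Big|\frac{e(\rho)}{4\pi\rho^2\delta}-p_\nu(\delta)\Big|\le C\delta^{M+1/2}.
\end{equation}
Consecutive integers correspond to values of $\rho a^2$ with ratio $1+O(L^{-2})$. Since $e$ is monotone, \eqref{eq:dyadic} holds for all $\delta\in[2^{-\nu-2},2^{-\nu}]$.

It follows that $|p_\nu-p_{\nu+1}|\le C2^{-\nu(M+1/2)}$ on $[2^{-\nu-2},2^{-\nu-1}]$. All norms on polynomials of degree at most $M$ are equivalent, so the $j$th coefficients of $p_\nu$ and $p_{\nu+1}$ differ by at most $C2^{-\nu(M+1/2-j)}$. They converge at this rate to limits $c_j$, with $c_0=1$, and \eqref{eq:dyadic} remains true with $\sum_{j\le M}c_j\delta^j$ in place of $p_\nu$. By uniqueness of asymptotic expansions the $c_j$ do not depend on $M$. Using the result for $M+1$ gives \eqref{eq:main}. Formula \eqref{eq:c12} is proved in Appendix~\ref{app:coeff}.
\end{proof}

\section{Reduction to a soft potential}\label{sec:red}

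In this section $b\le N^{-q_1}$. The exponent in $N^C$ is always an absolute constant, and $q_1$ is chosen large compared with it. Let $\wt\Psi>0$ be the normalized ground state of $\wt H$, and let $\Eper(v)$ be the ground state energy of \eqref{eq:H} on $\T^N$. The next two lemmas also hold, with the same proofs, if the coupling $h$ is replaced by any $h'\in[h/2,2h]$.

\begin{lemma}\label{lem:reg}
We have $|\nabla\log\wt\Psi|\le N^C/b$ everywhere. Let $r_0=b^{1/3}$. At a configuration $X_0$ where $|x_{12}|\le b$ and all other pair distances are at least $r_0$,
\[
\big|(\nabla_1-\nabla_2)\log\big(\wt\Psi/\wt f(x_{12})\big)\big|\le N^C/r_0 .
\]
\end{lemma}

\begin{proof}
Let $V=h\sum_{i<j}w(x_{ij})$ and $g=\log\wt\Psi$, so that $\Delta g+|\nabla g|^2=V-\wt E$. At a maximum of $|\nabla g|$, Bochner's identity gives $|\nabla^2g|^2\le|\nabla g||\nabla V|$. Hence $(|\nabla g|^2-V+\wt E)^2\le2N|\nabla g||\nabla V|$ there. As $|V-\wt E|\le N^Cb^{-2}$ and $|\nabla V|\le N^Cb^{-3}$, the first claim follows.

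Next we bound $\wt\Psi$ near $X_0$, using the Feynman--Kac formula on the covering space. Along any Brownian bridge of duration $t\le L^2$, the expected time integral of $hw(x_{ij})$ is at most
\[
Ch\int_0^t\min\Big(b^{-2},\frac t{t'(t-t')}+L^{-2}\Big)\dd t'\le Ch\log(L/b)\le1 .
\]
Jensen's inequality with $t=L^2$ gives $\max\wt\Psi\le e^{CN^2}\min\wt\Psi$.

Now take $t=r_0^2N^{-3}$ and a starting point $X$ with $|X-X_0|\le r_0/10$. Endpoints further than $r_0/10$ from $X$ have total probability at most $e^{-cN^3}$, so they are negligible by the last bound. For the other endpoints, the pairs other than $\{1,2\}$ contribute at most $CN^2t/r_0^2\le1$ to the expected integral of $V$. Therefore $C^{-1}\le\wt\Psi/e^{t\Delta}\wt\Psi\le C$ at $X$. The same splitting of endpoints gives $|\nabla\log e^{t\Delta}\wt\Psi|\le Cr_0/t$. So $\wt\Psi\le C\wt\Psi(X_0)$ on the ball of radius $r_0N^{-3}$ about $X_0$.

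On this ball $V=hw(x_{12})$. Let $\partial$ be a derivative in a direction that leaves $x_{12}$ fixed. If $\psi$ solves $\wt H\psi=\wt E\psi$ in the ball, then so does $\partial\psi$, and $\Delta\psi^2\ge2|\nabla\psi|^2-2\wt E\psi^2$. With a cutoff $\chi$, the function $\chi^2(\partial\psi)^2+N^Cr_0^{-2}\psi^2$ is thus a subsolution of $\Delta+2\wt E$. Since $\wt Er_0^2$ is small, the maximum principle applies. Two applications give $|\partial^2\wt\Psi|\le N^Cr_0^{-2}\wt\Psi(X_0)$ on a smaller ball.

Let now $\psi$ be $\wt\Psi/\wt\Psi(X_0)$ as a function of $x_{12}$ alone, with $x_1+x_2$ and the other particles frozen. On the disc of radius $r_0N^{-4}$ we have $|\psi|\le C$ and $|2\Delta\psi-hw\psi|\le N^Cr_0^{-2}$. Thus $\psi_0=\psi-\cG\psi$ is bounded and $|\Delta\psi_0|\le N^Cr_0^{-2}$. It follows that $|\nabla\psi_0|\le N^C/r_0$ on $B_b$. On $B_b$ we therefore have
\[
\psi=\psi_0(0)\wt f+\psi_1,\qquad \psi_1=(1-\cG)^{-1}(\psi_0-\psi_0(0)),\qquad |\psi_1|+b|\nabla\psi_1|\le N^Cb/r_0 .
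\]
Since $\wt f=1+O(h)$ and $|\nabla\wt f|\le Ch/b$ there, the second claim follows.
\end{proof}

\begin{lemma}\label{lem:compare}
Let $v\ge0$ be bounded, radial and supported in $\overline{B_{b^2}}$, with scattering length $\wt a$. Then $\Eper(v)\le\wt E+1$. If $\int v\le4\pi N$, then also $\Eper(v)\ge\wt E-1$.
\end{lemma}

\begin{proof}
Let $f$ be the scattering solution of $v$ that equals $\wt f$ outside $B_b$, and let $q=f/\wt f$. Then $0<q\le1$. For $|x|\ge b^2$ this holds because $\wt f$ is convex and $f$ is affine in $\log|x|$. For $|x|\le b^2$ it holds because $f\le1-ch\log(1/b)\le\wt f$. As $f$ is radially increasing, $|\nabla\log f|\le(4\pi|x|)^{-1}\int v$, and
\[
\|\nabla q\|_1\le Cb,\qquad \|\nabla\log q\|_1\le Cb\Big(1+\int v\Big).
\]
Put $q_{ij}=q(x_{ij})$ and $\Phi=\wt\Psi\prod_{i<j}q_{ij}$. The two scattering equations give $H\Phi=(\wt E-\cR)\Phi$, where
\[
\cR=2\sum_{i<j}\nabla_i\log q_{ij}\cdot(\nabla_i-\nabla_j)\log\frac{\wt\Psi}{\wt f(x_{ij})}+\sum_{i,j,k\text{ distinct}}\nabla_i\log q_{ij}\cdot\nabla_i\log q_{ik}.
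\]
Let $\Psi$ be the normalized ground state for $v$. Barta's inequality and the variational principle yield
\[
\wt E-\int|\cR|\Psi^2\le\Eper(v)\le\wt E+\|\Phi\|^{-2}\int|\cR|\Phi^2 .
\]
A $k$-particle marginal $\varrho$ of a ground state of energy $E$ satisfies $\Delta\varrho\ge-2E\varrho$. Hence $\varrho\le e^{2Et}e^{t\Delta}\varrho$, and $t=(1+E)^{-1}$ gives $\varrho\le C_k(1+E)^k$.

Suppose $\int v\le4\pi N$. Then $\Eper(v)\le CN^3$, so the marginals of $\Psi^2$ with $k\le4$ are at most $N^C$. In the first sum in $\cR$ we use the second bound of Lemma~\ref{lem:reg}, unless another pair is closer than $r_0$, in which case we use the first. This gives
\[
\int|\cR|\Psi^2\le N^C\Big(\|\nabla\log q\|_1\big(r_0^{-1}+r_0^2/b\big)+\|\nabla\log q\|_1^2\Big)\le N^Cb^{2/3}.
\]
For $\int|\cR|\Phi^2$ the same estimate holds with $\nabla q$ in place of $\nabla\log q$, using the marginals of $\wt\Psi^2$. No bound on $\int v$ is needed here. Finally $\|\Phi\|^2\ge1-N^Cb^2$.
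\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:red}]
Let $R=b^2$ and $v_R=v\one_{B_R}$. The construction in \cite[Theorem 3.6]{FGJMO} gives a bounded radial $v'$ with $0\le v'\le v_R$ and $\int v'\le4\pi N$, whose scattering length $a'$ satisfies
\[
\frac{2\pi}{\log(R/a)}-\frac{2\pi}{\log(R/a')}\le\frac1{\log^2(R/a)}\Big(\frac{4\pi}N+\frac12\int_{|x|>R}v\log^2\frac{|x|}a\Big).
\]
The integral is $O(h^\infty)$ by \eqref{eq:decay} and \eqref{eq:atilde}. Hence $0\le\log(a/a')\le C/N$.

Each of the potentials $v'$ and $\min(v_R,k)$, for $k$ large, therefore has the scattering length of $h'w$ for some $h'=h(1+O(1/N))$. This change of coupling changes $\wt E$ by $O(1)$. Lemma~\ref{lem:compare} and monotone convergence in $k$ give
\[
\wt E-C\le\Eper(v')\le\Eper(v_R)\le\wt E+C .
\]
Now apply the first part of Lemma~\ref{lem:box} to $v$ and the second part to $v'\le v$. The potential $v'$ satisfies \eqref{eq:decay} with $a'$ and $2C_0$.
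\end{proof}

\section{An approximate ground state}\label{sec:formal}

\subsection{The local energy}

To a configuration $X\in\T^N$ we associate the measures
\[
n=h\sum_i\boldsymbol\delta_{x_i},\qquad m=n-1,\qquad \eta=m-\sigma .
\]
Here $\sigma$ is a smooth function of mean zero. It will be nonzero only in the lower bound. For a kernel $f$ on $\T^k$ let
\[
I(f)=\int_{\neq}f\,\dd\eta^{\otimes k}.
\]
This means that each $\eta$ is expanded as $n-(1+\sigma)\dd x$, and all terms in which two variables carry the same particle label are dropped. For $k=0$ we put $I(f)=f$. We extend $I$ linearly to formal sums of kernels. A kernel in $k$ variables multiplied by $h^l$ has \emph{degree} $k+2l$.

Fix a large $D=D(q_0,M)$. We shall choose smooth, symmetric, translation invariant kernels $u_{k,l}$ on $\T^k$, and set
\[
U=\sum_{k\ge2,\ k+2l\le D}h^lu_{k,l},\qquad A(x)=\sum_{k,l}h^lk\,I\big(\nabla_1u_{k,l}(x,\cdot)\big).
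\]
\emph{Convention.} When a function built from the configuration, such as $A$, is evaluated at $x_i$ or integrated against $n$, particle $i$ is omitted from the measure $n$ inside it. This does not affect $\sigma$. For $\sigma=0$ we then have $A(x_i)=h^{-1}\nabla_iI(U)$.

In a product $I(f)I(g)$, some variables of $f$ share their labels with variables of $g$. Each shared variable is integrated against $hn$. This is the usual product formula for Poisson multiple integrals \cite{LP}. For symmetric kernels in $k$ and $k'$ variables we accordingly define
\begin{multline}\label{eq:Q}
\cQ(f,g)=kk'\sum_{r\ge0}\binom{k-1}r\binom{k'-1}rr!\,h^r\\
\times\sum_{J\subset\{0,\dots,r\}}\operatorname{Sym}\int\nabla_1f(y_0,\dots,y_r,\cdot)\cdot\nabla_1g(y_0,\dots,y_r,\cdot)\prod_{j\in J}\dd y_j ,
\end{multline}
where the variables not displayed are distinct. Writing $n=\eta+1+\sigma$ in $y_0,\dots,y_r$, and likewise in the other terms, we obtain
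\begin{multline}\label{eq:local}
\int(\dv A-|A|^2)\,\dd n+h^2\sum_{i<j}w(x_{ij})\\
=\cW+\int\sigma\Big(\dv A-|A|^2+w*\eta+\tfrac12w*\sigma\Big)\dd x-\cR_1,
\end{multline}
where
\[
\cW=\tfrac12L^2+I\big(\Delta U-\cQ(U,U)+\tfrac12w(x_{12})\big).
\]
The remainder $\cR_1$ collects the terms of $\int|A|^2\dd n$ in which $\sigma$ occurs in one of $y_1,\dots,y_r$ but not in $y_0$. Each of them carries a factor $h$.

\subsection{The recursion}

Let $\omega(p)=(p^4+2p^2\wh w(p))^{1/2}$ and $\Omega=\sum_j\omega(p_j)$. Define $\wh u(0)=0$ and $\wh u=\wh w/(\omega+p^2)$ for $p\ne0$. Then
\begin{equation}\label{eq:riccati}
\omega=p^2(1+2\wh u),\qquad \wh w=2p^2\wh u+2p^2\wh u^2\qquad(p\ne0).
\end{equation}
Take $u_{2,0}=\frac12u(x_{12})$. By \eqref{eq:riccati}, the $(k,l)=(2,0)$ component of $\Delta U-\cQ(U,U)+\frac12w$ is a constant kernel.

If $f$ and $g$ have degrees $d$ and $d'$, each term of \eqref{eq:Q} has degree at least $d+d'-2$. Equality holds only for $J=\{0,\dots,r\}$. The part of $2\cQ(f,u_{2,0})-\Delta f$ with the same degree as $f$ is
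\begin{equation}\label{eq:linear}
\Omega f+2k(k-1)h\int\nabla_1f(y_0,y_1,\cdot)\cdot\nabla u(y_0-y_1)\,\dd y_0\dd y_1 .
\end{equation}
So for $(k,l)\ne(2,0)$ of degree at most $D$, the $(k,l)$ component of $\cQ(U,U)-\Delta U$ has the form $\Omega u_{k,l}+S_{k,l}$, with $u_{0,l}=u_{1,l}=0$. The kernel $S_{k,l}$ is a sum of terms from \eqref{eq:Q} which involve only $u_{k+2,l-1}$ and kernels of lower degree. We proceed by increasing degree, and by increasing $l$ within each degree, and define
\begin{equation}\label{eq:recursion}
u_{k,l}=-\Omega^{-1}(S_{k,l}-\text{its mean})\quad(k\ge2),\qquad e_l=-L^{-2}S_{0,l}\quad(l\ge1).
\end{equation}
These objects depend on neither $h$ nor $D$.

\subsection{Bounds on the kernels}

Call $G:\T^k\to[0,\infty)$ an \emph{envelope} if it is invariant under common translations, changes by at most a bounded factor over distances at most $1$, and satisfies $\int G\,\dd x_2\cdots\dd x_k\lesssim1$. Then $G\lesssim1$. Sums and marginals of envelopes are envelopes. So are products of two envelopes with at least one variable in common. Put
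\[
\varpi=1+\sum_{i<j}(|x_{ij}|+b)^{-1}.
\]
We write $f\in\cK^\alpha$ if there is an envelope $G$ such that
\begin{equation}\label{eq:class}
|\partial^\mu f|\le C_\mu r^{-|\mu|}\varpi^\alpha G
\end{equation}
whenever $0<r\le1$ and each differentiated variable is at distance at least $r$ from all other variables. The case $\mu=0$ is included.

\begin{lemma}\label{lem:kernels}
We have $\nabla_1u_{k,l}\in\cK^1$. Every kernel in $\cQ(u_{k,l},u_{k',l'})$ with at least one variable belongs to $\cK^2$, and those with no variable are $\lesssim L^2$ in absolute value. In particular $|e_l|\lesssim1$.
\end{lemma}

\begin{proof}
\emph{Step 1: the basic kernels.} Let $P_t$ be the convolution kernel of $e^{-t\omega}$ on $\T$. Put $r_t=\max(t,\sqrt t)$ and $\kappa_t=r_t^{-1}e^{-ct/L}$, so that $\int_0^\infty\kappa_t\,\dd t\lesssim1$. Let $\bar P_t$ be the periodization of $r_t^{-2}(1+|x|/r_t)^{-3}$. We claim that
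\begin{equation}\label{eq:basic}
\begin{gathered}
|x|^{|\mu|}|\partial^\mu P_t|\le C_\mu\bar P_t,\qquad |x|^{|\mu|}|\partial^\mu\nabla P_t|\le C_\mu\kappa_t\bar P_t,\\
|x|^{|\mu|}|\partial^\mu\nabla u|\le C_\mu(|x|+b)^{-1}(1+|x|)^{-1}.
\end{gathered}
\end{equation}
Uniformly in $b$, the function $\omega$ is comparable to $|p|+p^2$, and $|\partial^\mu\omega|\le C_\mu|p|^{-|\mu|}\omega$. Hence $g(p)=e^{-t\omega(p/r_t)}$ satisfies $|\partial^\mu(g-1)|\le C_\mu|p|^{1-|\mu|}$ for $|p|\le1$, and Schwartz bounds for $|p|\ge1$, uniformly in $t$. By dyadic decomposition, the $\mu$th derivative of its Fourier transform is $O((1+|x|)^{-3-|\mu|})$. Scaling and periodizing give the first two bounds without the exponential factor. For $t\ge L$ that factor is read off from the Fourier series of $\nabla P_t$. The last bound follows by dyadic decomposition from
\[
|\partial^\mu(p\wh u)|\le C_{\mu,j}|p|^{-|\mu|}(1+|p|)^{-1}(1+b|p|)^{-j}.
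\]

\emph{Step 2: the case $\mu=0$.} By \eqref{eq:recursion},
\[
\nabla_1u_{k,l}=-\int_0^\infty\big(\nabla P_t\otimes P_t^{\otimes(k-1)}\big)*S_{k,l}\,\dd t .
\]
Each kernel in the lemma is therefore a finite sum of integrals, over times and internal points, of products of $\nabla u$, $P_t$ and $\nabla P_t$ at differences of points. We prove the bound $\varpi^\alpha G$ for the larger integral in which each factor is replaced by its majorant from \eqref{eq:basic}.

We use induction. The majorant of $\nabla u$ is at most $C\varpi(1+|x|)^{-2}$. A product as in \eqref{eq:Q} of two functions bounded by $\varpi G$ is bounded by $\varpi^2G'$. Integrating out a variable preserves this form, because $\int_{B_1}(|y|+b)^{-2}\dd y\lesssim1$. It remains to show that
\begin{equation}\label{eq:gain}
\int_0^\infty\kappa_t\,\bar P_t^{\otimes k}*(\varpi^2G)\,\dd t\le\varpi G'
\end{equation}
for an envelope $G'$.

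For $t\ge1$, $\bar P_t$ is slowly varying on the unit scale. So $\varpi^2$ may be replaced by its local averages, which are $\lesssim1$. The functions $\bar P_t^{\otimes k}*G$ are envelopes uniformly in $t$, and this part of the integral is bounded by an envelope.

For $t\le1$ use $\bar P_t\le\bar P_t\one_{B_1}+C\bar P_1$, and consider the term $(|x_{12}|+b)^{-2}G$. If variable $1$ or $2$ is convolved with $\bar P_1$, the singularity is again averaged out. Otherwise $G$ can be frozen in these two variables. We then use $\bar P_t*\bar P_t\le C\bar P_t$ and
\[
\bar P_t*(|\cdot|+b)^{-2}\lesssim(|\cdot|+b+\sqrt t)^{-2}.
\]
The latter follows from the trivial bound $Cb^{-2}$ and from splitting the integral at $|y|=(|x|+\sqrt t)/2$. In all cases the result is $\lesssim(1+(|x_{12}|+b+\sqrt t)^{-2})\,\bar P_1^{\otimes k}*G$. Since $\int_0^\infty t^{-1/2}(r+\sqrt t)^{-2}\dd t=2/r$, we obtain \eqref{eq:gain}.

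\emph{Step 3: derivatives.} Take $\chi\in C_c^\infty(B_{1/2})$ with $\chi(0)=1$. Let
\[
F_z(y)=y+\sum_jz_j\,\chi((y-x_j)/r),
\]
summed over the variables to be differentiated. For small $z_j\in\R^2$ this is a diffeomorphism of $\T$. It moves these $x_j$ by $z_j$ and fixes the other external points. Substitute $y\mapsto F_z(y)$ for all internal points and differentiate in $z$ at $0$. Each derivative of a Jacobian costs $C/r$. The $j$th derivative of a factor $g(F_z(y)-F_z(y'))$ is at most $C(|y-y'|/r)^j|\nabla^jg(y-y')|$. By \eqref{eq:basic}, $|\partial^\mu f|$ is bounded by $C_\mu r^{-|\mu|}$ times the integral estimated in Step 2.
\end{proof}

\subsection{Configurations of almost uniform density}

From now on
\begin{equation}\label{eq:param}
\eps=h^{1/50},\qquad\lambda=\eps^2,\qquad\ell=\eps^6 .
\end{equation}
Let $\phi=\ell^{-2}w_1(\cdot/\ell)$. We call $(X,\sigma)$ \emph{calm} if
\begin{equation}\label{eq:calm}
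\phi*n\le\tfrac32,\qquad|\sigma|\le2,\qquad\Big|\int\psi\,\dd\eta\Big|\lesssim\eps\lambda^2\big(\|\psi\|_\infty+\lambda\|\nabla\psi\|_\infty\big)
\end{equation}
for all $\psi$ supported in a disc of radius $\lambda$.

A nonnegative function $g$ is \emph{regular} if it changes by at most a bounded factor over distances at most $\ell$. By the first condition in \eqref{eq:calm}, discs of radius $\ell$ have $n$-mass $O(\ell^2)$. Hence $\int g\,\dd n\le C\int g\,\dd x$ for regular $g$. A \emph{weight} is a regular function $g$, independent of $X$, with $\int g\lesssim1$. Examples are $(|x|+\ell)^{-2}$ and envelopes in two variables. Sums and convolutions of weights are weights.

Close pairs of particles are recorded by
\[
s(x)=\frac{\one_{\{|x|\le2\ell\}}}{|x|+b},\qquad \mathfrak p_\alpha=h^2\sum_{j\ne k}s(x_{jk})^\alpha\boldsymbol\delta_{x_j},\qquad\Sigma_\alpha=g*\mathfrak p_\alpha\qquad(\alpha=1,2),
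\]
where the weight $g$ may change from line to line. Note that $\Sigma_1\le3\ell\Sigma_2$. Finally let $K$ be convolution with $\nabla u$, and write $A=K\eta+\xi$.

\begin{lemma}\label{lem:eval}
Let $(X,\sigma)$ be calm, and let $\bar\beta$ be regular.
\begin{enumerate}
\item[(a)] $|\cW-L^2\mathcal E_M|\lesssim L^2h^{M+1}+1$.
\item[(b)] $|\xi|\lesssim\eps^2+s*n+\Sigma_1$ and $|A|\lesssim\eps+s*n+\Sigma_1$. Moreover,
\[
\int\bar\beta\,(|\xi|+|A|^2)\,\dd x\lesssim\eps^2\int\bar\beta\,(1+\Sigma_2)\,\dd x .
\]
\item[(c)] If $\beta=\phi*\beta_0$ is a vector field with $|\beta|\le\bar\beta$, then
\[
\Big|\int\beta\cdot A\,\dd n-\int\beta\cdot K\eta\,\dd x\Big|\lesssim\int|\beta_0|\,(\eps|\phi*m|+\ell)\,\dd x+\int\bar\beta\,(\eps^2+\Sigma_1)\,\dd x .
\]
\item[(d)] Let $G$ be an envelope. The integral of $\varpi^2G$ against $\bar\beta\,\dd x$ in one variable and against $n+\dd x$ in the others, with distinct labels, is $\lesssim\int\bar\beta\,(\ell^{-2}+\Sigma_2)\,\dd x$.
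\end{enumerate}
\end{lemma}

\begin{proof}
In each variable of a multiple integral insert a smooth partition of unity, subordinate to discs of radius $\lambda$ with bounded overlap. In a given term, call a variable isolated if its disc is at distance at least $2\lambda$ from the other discs. In $A(x)$ we also require this distance from $x$. An isolated variable cannot share a label with another variable. By \eqref{eq:class} and \eqref{eq:calm}, we may therefore replace $\dd\eta$ by $\eps\,\dd y$ in every isolated variable, and the kernel by $\varpi^\alpha G$. In the other variables we use $|\eta|\le n+3\,\dd y$.

Suppose that $q$ of the $k$ variables are not isolated. A spanning forest then confines at least $q/2$ of them to discs of radius $C\lambda$ about other points. So this region has $G$-measure $\lesssim\lambda^q$, with one point held fixed. If $\iota$ denotes the number of isolated variables, summing over all terms gives
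\begin{equation}\label{eq:count}
\int G\eps^{\iota}\lesssim\eps^k,\qquad\int G\eps^{2\iota}\lesssim\eps^{2k}.
\end{equation}

(a) Since $\varpi\le C/b$, we get $|I(f)|\lesssim L^2b^{-2}\eps^k$ for $f\in\cK^2$. The terms of degree greater than $D$ thus contribute $\lesssim L^2b^{-2}\eps^D\le L^2h^{M+1}$ to $\cW$, if $D$ is large. By \eqref{eq:recursion} the remaining terms are $L^2\sum_{l\le D/2}e_lh^l$ and constant kernels in $k\ge1$ variables, of size $\lesssim L^{-2(k-1)}$. As $\eta$ has total mass zero, integrating one variable first shows $|I(1)|\le CL^{2(k-1)}$. This proves (a).

(b) Consider $I(f(x,\cdot))$ with $f\in\cK^1$ and $k$ integrated variables. We have $\varpi\le2\varpi_\ell+\sum_{i<j}s(x_{ij})$, where $\varpi_\ell$ is $\varpi$ with $b$ replaced by $\ell$. In the part with $\varpi_\ell$ all measures may be replaced by Lebesgue measure. By Cauchy--Schwarz, \eqref{eq:count} and $\int\varpi_\ell^2G\lesssim1$, this part is $\lesssim\eps^k$. In the part with $s$ we discard the factors $\eps$ and obtain $\lesssim\ell+s*n+\Sigma_1$. Every term of $\xi$ has $k\ge2$ or a factor $h$, so the pointwise bounds follow. By Cauchy--Schwarz, $(s*n)^2\le C\ell^2s^2*n$ and $\Sigma_1^2\lesssim\ell^2\Sigma_2$. Together with $\int s\le C\ell$ and $\int s^2\lesssim1$, this gives the integrated bound.

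(c) Let $\bar A=\phi*K\eta$. The argument just given, applied to the kernel $\phi*\nabla u$, shows $|\bar A|\lesssim\eps$. By \eqref{eq:basic},
\[
|\nabla\phi*\nabla u|\le C(|x|+\ell)^{-2},\qquad|\nabla u-\phi*\nabla u|\le Cs+C\ell(|x|+\ell)^{-2}.
\]
Hence $|\nabla\bar A|\lesssim1$ and $|K\eta-\bar A|\lesssim\ell+s*n$. Both $\nabla u$ and $\phi*\nabla u$ vanish at $0$, so omitting particle $i$ does not change $K\eta$ or $\bar A$ at $x_i$. The quantity to be estimated is
\[
\int\beta_0\cdot\phi*(\bar Am)\,\dd x+\int\beta\cdot(K\eta-\bar A)\,\dd m+\int\beta\cdot\xi\,\dd n .
\]
For the first term use $|\phi*(\bar Am)-\bar A\,\phi*m|\lesssim\ell$. For the other two use the pointwise bounds and $\int\bar\beta\,(s*n)\,\dd n=\int\bar\beta\,\dd\mathfrak p_1\le C\int\bar\beta\,\Sigma_1\dd x$.

(d) Use $\varpi^2\le C\ell^{-2}+C\sum_{i<j}s(x_{ij})^2$. If both variables of a factor $s^2$ are integrated against $n$, we obtain $\Sigma_2$. Otherwise we use $\int s^2\lesssim1$.
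\end{proof}

\section{Upper bound}\label{sec:upper}

In this section $\sigma=0$ and $\Phi=e^{-I(U)/h}$. By \eqref{eq:local}, $\wt H\Phi=h^{-1}\cW\Phi$. All configurations in
\[
\mathcal A=\{X:\|\phi*m\|_\infty\le\eps\}
\]
are calm, as one sees by writing $m=\phi*m+(m-\phi*m)$. With independent standard Brownian motions $W_i$, consider the diffusion
\begin{equation}\label{eq:sde}
\dd x_i=-2A(x_i)\,\dd t+\sqrt2\,\dd W_i .
\end{equation}

\begin{lemma}\label{lem:stay}
For each fixed $q$ there is a configuration $X_0$ from which \eqref{eq:sde} stays in $\mathcal A$ up to time $t_*=h^{-q}$ with probability at least $1/2$.
\end{lemma}

\begin{proof}
Choose $X_0$ with $\|\phi*m\|_\infty\le\eps^2$. Independent uniform points have this property with high probability, by Bernstein's inequality. Put $d=\eps^2\ell$ and $\vartheta=\eps^2d^2$, and divide time into steps of length $\vartheta$. Let $\tau$ be the first time at which either $\|\phi*m\|_\infty=\eps$, or the integral of some $|A(x_i)|$ since the start of the current step equals $d$.

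Let $F$ be a smooth function on $\T$ with $|\nabla F|\le C$ that equals $(|x|^2+b^2)^{1/2}$ on $B_1$. By the exponential martingale inequality, the following holds with probability $1-O(h^\infty)$. During each step before $t_*$, all $W_i$ and all martingales $\int\nabla F(x_{jk})\cdot\dd(W_j-W_k)$ oscillate by at most $d$. We work on this event.

Let $J$ be the part of a step that precedes $\tau$. Each particle moves by at most $Cd$ during $J$. Since $\Delta F\ge(|x|+b)^{-1}$ on $B_1$, It\^o's formula for $F(x_{jk})$ gives $\int_Js(x_{jk})\,\dd t\le Cd$. For fixed $j$, only $O(\ell^2/h)$ indices $k$ contribute. Therefore, uniformly in $x$ and $i$,
\begin{equation}\label{eq:timeavg}
\int_J\big(\Sigma_1(x)+\Sigma_1(x_i)+s*n(x_i)\big)\,\dd t\lesssim\ell^2d=\eps^2\vartheta .
\end{equation}
By Lemma~\ref{lem:eval}(b), $\int_J|A(x_i)|\,\dd t\lesssim\eps\vartheta$, which is much smaller than $d$. So the second alternative in the definition of $\tau$ does not occur before $t_*$.

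Fix $t\in\vartheta\mathbb N$ with $t\le t_*$, and fix $x$ in a grid of spacing about $d$. For $t'\le t$ let $\psi_{t'}=(\phi*P_{t-t'})(\cdot-x)$ and $\beta=\nabla\psi_{t'}$. If $t\le\tau$, It\^o's formula and $\omega=p^2(1+2\wh u)$ give
\begin{equation}\label{eq:duhamel}
\phi*m_t(x)=P_t*\phi*m_0(x)-2\int_0^t\Big(\int\beta\cdot A\,\dd n-\int\beta\cdot Km\,\dd x\Big)\dd t'+\mathcal M,
\end{equation}
where $\mathcal M=\sqrt2\,h\sum_i\int_0^{t\wedge\tau}\beta(x_i)\cdot\dd W_i$. The first term is $O(\eps^2)$.

For the second term apply Lemma~\ref{lem:eval}(c) with
\[
\beta_0=\nabla P_{t-t'}(\cdot-x),\qquad\bar\beta=C\kappa_{t-t'+\ell^2}\bar P_{t-t'+\ell^2}(\cdot-x).
\]
The space-time integrals of $|\beta_0|$ and $\bar\beta$ are $\lesssim1$. Since $\vartheta\le\ell^2$, the function $\bar\beta$ changes by a bounded factor during a step. By \eqref{eq:timeavg} and $|\phi*m|\le\eps$, the second term is $\lesssim\eps^2$.

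The quadratic variation of $\mathcal M$ is at most $Ch\iint\bar\beta^2\lesssim h\ell^{-3}=\eps^{32}$. Hence, with probability $1-O(h^\infty)$, we have $|\mathcal M|\le\eps^2$ for all the polynomially many pairs $(t,x)$.

Suppose now that $\tau\le t_*$. Apply \eqref{eq:duhamel} at the last grid time before $\tau$. Moving $x$ and all particles by $O(d)$ changes $\phi*m(x)$ by $O(d/\ell)=O(\eps^2)$. So $\|\phi*m_\tau\|_\infty\lesssim\eps^2$, which contradicts the definition of $\tau$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
The operator $-\Phi^{-1}\wt H\Phi$ is the generator of \eqref{eq:sde} minus $h^{-1}\cW$. By the Feynman--Kac formula and Lemma~\ref{lem:stay},
\[
\tfrac12\Phi(X_0)\exp\Big(-\frac{t_*}h\sup_{\mathcal A}\cW\Big)\le(e^{-t_*\wt H}\Phi)(X_0)\le\|e^{-\wt H}\|_{L^2\to L^\infty}\,e^{-(t_*-1)\wt E}\,\|\Phi\|_2 .
\]
The operator norm is at most $C^N$. By Lemma~\ref{lem:kernels}, $|\nabla\log\Phi|\le h^{-C}$ on all of $\T^N$. Hence $\log(\|\Phi\|_2/\Phi(X_0))\le h^{-C}$, with $C$ independent of $q$. Taking $q$ large gives $h\wt E\le\sup_{\mathcal A}\cW+1$. As $h\wt E=L^2\wt E/N$, Lemma~\ref{lem:eval}(a) completes the proof.
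\end{proof}

\section{Lower bound}\label{sec:lower}

Write $\Psi=\wt\Psi$, and let $\E$ and $\mathbb P$ refer to the translation invariant probability density $\Psi^2$.

\subsection{An a priori bound on the density}

Adding a particle in the constant state raises the ground state energy by at most $hN/L^2=1$. Put $V_i=h\sum_{j\ne i}w(x_{ij})$. Let $\chi$ be a function of $x_i$, and let $F>0$ be independent of $x_i$. Apply the identity $\langle g\Psi,(\wt H-\wt E)g\Psi\rangle=\E|\nabla g|^2$ to $g=\chi\sqrt F$, and bound the Hamiltonian of the other $N-1$ particles below by $\wt E-1$. This gives
\begin{equation}\label{eq:remove}
\int F\big(|\nabla_i(\chi\Psi)|^2+V_i\chi^2\Psi^2\big)\le\E\Big[F\Big(|\nabla\chi|^2+\chi^2+\tfrac14\chi^2|\nabla\log F|^2\Big)\Big].
\end{equation}

We also need a one-body inequality. Let $Q$ be a square, let $0\le V\le h^{-C}$, and let bars denote averages over $Q$. Then
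\begin{equation}\label{eq:sob}
\int_QV|\psi-\bar\psi|^2\lesssim(1+\bar V)\,|Q|\int_Q|\nabla\psi|^2 .
\end{equation}
This follows from H\"older's inequality and $\|\psi-\bar\psi\|_{L^{2q}(Q,\dd x/|Q|)}\le Cq\|\nabla\psi\|_{L^2(Q)}$, with $q=|\log h|$.

\begin{lemma}\label{lem:tail}
The event $\mathcal C=\{\phi*n\le\frac32\text{ on }\T\}$ has probability $1-O(h^\infty)$.
\end{lemma}

\begin{proof}
Let $r=\eps\ell$. Let $\varphi$ be the periodization of $\exp(-(1+|x|^2/r^2)^{1/2})$, normalized by $\int\varphi=1$. Then $|\nabla^j\varphi|\le C_jr^{-j}\varphi$. Fix $x\in\T$ and $0\le p\le1/\eps$, and put
\[
\nu=\varphi*n(x),\qquad F=(1+\nu)^p,\qquad F_i=(1+\nu-h\varphi(x-x_i))^p .
\]
We have $F_i=F(1+O(phr^{-2}))$ and $|\nabla\log F_i|^2\le Cp^2hr^{-4}=o(1)$. Use \eqref{eq:remove} with $F_i$ and $\chi^2=\varphi(x-x_i)$, integrate by parts, and sum over $i$. The result is
\begin{equation}\label{eq:tail1}
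h\sum_i\int F_i\,\varphi(x-x_i)\big(|\nabla_i\Psi|^2+V_i\Psi^2\big)\le\E\big[F\big((1+o(1))\nu+\tfrac12\Delta_x\nu\big)\big].
\end{equation}
The quantity $\E[F\Delta_x\nu]$ does not depend on $x$, and its integral over $x$ is nonpositive. So we may drop it.

Tile $\T$ by squares $Q$ of side about $\eps r$. On each of them $\varphi(x-\cdot)$ equals its average $\varphi_Q$ up to a factor $1+O(\eps)$. Apply \eqref{eq:sob} to $V\min(1,2/\bar V)$, and use $\psi^2\ge(1-\eps)\bar\psi^2-\eps^{-1}(\psi-\bar\psi)^2$ and Poincar\'e's inequality. This gives
\[
\int_Q\big(|\nabla\psi|^2+V\psi^2\big)\ge(1-\eps)\min(\bar V,2)\int_Q\psi^2 .
\]
Let $Q^\circ$ be $Q$ without a boundary layer of width $b$, and let $\nu_Q=(n(Q^\circ)-h)_+/|Q|$. The average of $V_i$ over $x_i\in Q$ is at least $\nu_Q$. Since $\nu_Q\min(\nu_Q,2)\ge2\nu_Q-1$, the left side of \eqref{eq:tail1} is at least
\[
(1-o(1))\,\E\Big[F\sum_Q\varphi_Q|Q|(2\nu_Q-1)\Big].
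\]
On average over translations of the tiling, the sum is at least $(2-o(1))\nu-1-o(1)$. Hence $\E[F\nu]\le(1+o(1))\E F$, and so $\E(1+\nu)^{p+1}\le2.1\,\E(1+\nu)^p$.

Iterating up to $p=\lfloor1/\eps\rfloor$ gives $\mathbb P(\nu>1.2)\le e^{-c/\eps}$. By a union bound over a grid of spacing $\eps r$, we have $\varphi*n\le1.3$ everywhere with probability $1-O(h^\infty)$. Finally $\phi\le\phi*\varphi+C\eps\ell^{-2}\one_{B_\ell}$, so on this event $\phi*n\le1.3+C\eps$.
\end{proof}

\subsection{Removing large fluctuations}

Let $T=-\nabla-2K$, with symbol $-ip\,\omega/p^2$. On functions of mean zero it has a left inverse $T^{-1}$, with symbol $ip/\omega$ and with value $0$ at $p=0$. As in \eqref{eq:basic}, the kernels $g$ of $T^{-1}$ and $KT^{-1}$ satisfy $|g|+|x||\nabla g|\le C|x|^{-1}(1+|x|)^{-1}$. In particular their $L^1$ norms are $\lesssim1$.

We use the smoothed threshold functions
\[
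\theta_\pm(t)=\eps^2\log\big(1+e^{(\pm t-2\eps)/\eps^2}\big),\qquad\theta=\theta_+-\theta_-,\qquad\Theta=\theta_++\theta_- .
\]
They satisfy
\begin{equation}\label{eq:theta}
|\theta|\le\Theta,\quad|\theta'|,|\Theta'|\le\eps^{-2}\Theta,\quad|t-\theta|\le3\eps,\quad t\theta\ge\theta^2+\eps\Theta-O(h^\infty).
\end{equation}
For the last inequality, note that $t-\theta\ge\eps$ when $t\ge3\eps/2$, and that $\Theta$ is exponentially small when $|t|\le3\eps/2$.

Define the following functions on $\T$, which depend smoothly on $X$:
\begin{gather*}
y=T(\phi*m),\qquad z=(\theta(y_1),\theta(y_2)),\qquad Z=\Theta(y_1)+\Theta(y_2),\\
\sigma=T^{-1}(\phi*z),\qquad\zeta=\tfrac12\phi*z,\qquad\beta_0=(KT^{-1}+\tfrac12)z,\qquad\beta=\phi*\beta_0=K\sigma+\zeta .
\end{gather*}
These are always built from the full configuration. The kernel bounds give
\begin{equation}\label{eq:barbeta}
|\sigma|+|\nabla\sigma|+|\beta|\le\bar\beta:=C(|\cdot|+\ell)^{-2}*Z,\qquad\|\beta_0\|_1\lesssim\|Z\|_1 .
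\end{equation}
Since $\|y-z\|_\infty\le C\eps$, we also have
\begin{equation}\label{eq:sigma}
\|\phi*m-T^{-1}z\|_\infty\lesssim\eps,\qquad\|\phi*\phi*m-\sigma\|_\infty\lesssim\eps .
\end{equation}
Thus $(X,\sigma)$ is calm for \emph{every} $X\in\mathcal C$.

The next lemma shows that large fluctuations do not make close pairs more likely.

\begin{lemma}\label{lem:pairs}
For every $x$ we have $\E[\one_{\mathcal C}Z(x)\Sigma_2(x)]\lesssim\E[\one_{\mathcal C}Z(x)]+O(h^\infty)$.
\end{lemma}

\begin{proof}
Let $F_i$ be $Z(x)$ computed without particle $i$. We have $|T\phi|\le C\ell^{-3}$ and $|\nabla T\phi|\le C\ell^{-2}(|\cdot|+\ell)^{-2}$. By \eqref{eq:theta}, $F_i$ is comparable to $Z(x)$. Moreover, on $\mathcal C$,
\[
|\nabla\log F_i|^2\le Ch\eps^{-4}\ell^{-6}\le1 .
\]
Off $\mathcal C$, both $F_i$ and $|\nabla\log F_i|$ are at most $h^{-C}$.

Let $Q$ be a square of side $\ell$, and let $V=h\sum_{k\ne i}s(\cdot-x_k)^2$. If the configuration without particle $i$ satisfies $\phi*n\le\frac32$, then $\bar V\lesssim1$. In that case \eqref{eq:sob} gives $\int_QV\psi^2\lesssim\int_Q(\psi^2+\ell^2|\nabla\psi|^2)$. Apply this to $\Psi$ in the variable $x_i$. Then use \eqref{eq:remove} with $F_i$ and a cutoff $\chi$ that equals $1$ on $Q$ and is supported in the doubled square $2Q$. Summing over $i$ and using Lemma~\ref{lem:tail},
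\[
\E[\one_{\mathcal C}Z(x)\mathfrak p_2(Q)]\lesssim\E[\one_{\mathcal C}Z(x)n(2Q)]+O(h^\infty)\lesssim|Q|\,\E[\one_{\mathcal C}Z(x)]+O(h^\infty).
\]
Now sum over squares against the weight that defines $\Sigma_2$.
\end{proof}

\subsection{Conclusion: proof of Theorem~\ref{thm:lower}}

Let $\mathsf A_i=A(x_i)+\beta(x_i)$, where $A$ is built from $\eta=m-\sigma$. Expanding $\sum_i\|\nabla_i\Psi+\mathsf A_i\Psi\|^2\ge0$ gives
\begin{equation}\label{eq:barta}
h\wt E\ge\E\,\mathcal V,\qquad\mathcal V=h\sum_i\big(\dv_i\mathsf A_i-|\mathsf A_i|^2\big)+h^2\sum_{i<j}w(x_{ij}).
\end{equation}
Let $\cR_2$ be the part of $h\sum_i\dv_i\mathsf A_i$ that comes from the dependence of $z$ on $x_i$. Then $\mathcal V$ is the sum of \eqref{eq:local}, of $\int(\dv\beta-2\beta\cdot A-|\beta|^2)\,\dd n$, and of $\cR_2$.

Insert $A=K\eta+\xi$ and $n=1+m$. The quadratic terms are
\[
\langle\sigma,\dv K\eta+w*\eta+\tfrac12w*\sigma\rangle+\langle m,\dv\beta\rangle-2\langle\beta,K\eta\rangle-\|\beta\|_2^2 .
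\]
With $m=\eta+\sigma$ and $\beta=K\sigma+\zeta$, the terms without $\zeta$ cancel by \eqref{eq:riccati}. What remains is $\langle Tm,\zeta\rangle-\|\zeta\|_2^2$, and $\langle Tm,\zeta\rangle=\frac12\langle y,z\rangle$. Thus
\begin{equation}\label{eq:V}
\begin{split}
\mathcal V={}&\cW+\Big[\tfrac12\langle y,z\rangle-\|\zeta\|_2^2-\int|\beta|^2\dd m\Big]-\int\big(\nabla\sigma\cdot\xi+\sigma|A|^2\big)\dd x\\
&-2\Big(\int\beta\cdot A\,\dd n-\int\beta\cdot K\eta\,\dd x\Big)-\cR_1+\cR_2 .
\end{split}
\end{equation}
By \eqref{eq:recursion} and Lemma~\ref{lem:kernels}, each term is at most $h^{-C}$ in absolute value for every configuration. So the complement of $\mathcal C$ contributes $O(h^\infty)$ to \eqref{eq:barta}. From now on let $X\in\mathcal C$.

\emph{The bracket.} The symbol of $KT^{-1}+\frac12$ is the symmetric matrix $\frac12-p\otimes p\,\wh u/\omega$. By \eqref{eq:riccati} it lies between $0$ and $\frac12$. As $|\wh\phi|\le1$,
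\[
\|\beta_0\|_2\le\tfrac12\|z\|_2,\qquad\|\zeta\|_2^2-\|\beta\|_2^2\le\tfrac14\|z\|_2^2-\|\beta_0\|_2^2 .
\]
By Jensen's inequality, $\int|\beta|^2\dd n\le\int|\beta_0|^2\,\phi*n\le\frac32\|\beta_0\|_2^2$. Hence $\|\zeta\|_2^2+\int|\beta|^2\dd m\le\frac38\|z\|_2^2$. By \eqref{eq:theta}, the bracket is at least
\begin{equation}\label{eq:positive}
\tfrac18\|z\|_2^2+\tfrac\eps2\|Z\|_1-O(h^\infty).
\end{equation}

\emph{The errors.} By \eqref{eq:barbeta} and Lemma~\ref{lem:eval}(b), the third term of \eqref{eq:V} is $\lesssim\eps^2\int\bar\beta(1+\Sigma_2)$ in absolute value. By Lemma~\ref{lem:eval}(c) and \eqref{eq:sigma}, the fourth is
\[
\lesssim\eps\|z\|_2^2+\eps^2\|Z\|_1+\eps^2\int\bar\beta(1+\Sigma_2).
\]
Each term of $\cR_1$ contains a factor $h$ and one variable integrated against $\sigma$. For $\cR_2$, \eqref{eq:theta} gives $|\nabla_{x_i}z|\le Ch\eps^{-2}\ell^{-4}Z$. Hence the derivatives of $\sigma$ and $\beta$ with respect to $x_i$ are at most $Ch\eps^{-2}\ell^{-4}\bar\beta$. By Lemma~\ref{lem:eval}(d) and \eqref{eq:param},
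\[
|\cR_1|+|\cR_2|\lesssim h\eps^{-2}\ell^{-4}\int\bar\beta(\ell^{-2}+\Sigma_2)\le\eps^2\int\bar\beta(1+\Sigma_2).
\]
Absorb the convolution in $\bar\beta$ into the weight of $\Sigma_2$. The total error is then
\[
\lesssim\eps\|z\|_2^2+\eps^2\int Z(1+\Sigma_2)\,\dd x .
\]
By Lemma~\ref{lem:pairs}, its expectation on $\mathcal C$ is dominated by that of \eqref{eq:positive}, up to $O(h^\infty)$. We conclude that $h\wt E\ge\E[\one_{\mathcal C}\cW]-O(h^\infty)$. Lemmas~\ref{lem:eval}(a) and~\ref{lem:tail} finish the proof.\qed

\appendix

\section{Reduction to a finite torus}\label{app:box}

\begin{lemma}\label{lem:box}
Assume \eqref{eq:standing}. Let $v$ satisfy \eqref{eq:decay} with $\log(1/a)=(4\pi+o(1))/h$, and let $v_R=v\one_{B_{b^2}}$. Then $h\,e(1/h)\le\Eper(v_R)/N+CL^{-1/2}$. If $v=v_R$, then also $h\,e(1/h)\ge\Eper(v)/N-CL^{-1/2}$.
\end{lemma}

\begin{proof}
Put $\rho=1/h$. The leading term of \eqref{eq:old} gives $e(t\rho)=(\frac12+o(1))t^2\rho$ for fixed $t>0$. By convexity, $e$ has a bounded Lipschitz constant on $[0,4\rho]$.

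By \cite[Lemma A.1]{FGJMO}, a periodic $N$-particle state yields a Dirichlet state on a square of side $L+2$, whose energy for $v_R$ is larger by at most $CN/L$. Place copies of it on a lattice of period $L+3$. By \eqref{eq:decay}, the tail $v-v_R$ adds at most $CN^2a^{\eta_0}b^{-4-2\eta_0}=O(h^\infty)$ per copy. This bounds $e(N/(L+3)^2)$, and the Lipschitz bound gives the first claim.

For the second claim let $k=\lceil\sqrt L\rceil$ and $l=L/k-1$. Let $E^{\rm D}(j)$ be the Dirichlet energy of $j$ particles in a square of side $l$, and let $E^{\rm c}$ be its lower convex envelope. Gluing copies gives $E^{\rm D}(j)\ge(l+1)^2e(j/(l+1)^2)$. As $e(\rho')/\rho'$ is nondecreasing,
\begin{equation}\label{eq:A1}
E^{\rm D}(j)\ge4j\qquad\text{for }j\ge10\rho l^2 .
\end{equation}

Take a cutoff $0\le\chi\le1$ supported in the square, with $\|\chi\|_2^2\ge l^2-Cl$ and $\|\nabla\chi\|_2^2\le Cl$. Localize a near-minimizer of density $\rho'$ in a very large box by a translate of $\chi$. That is, take the mixed Fock space state whose reduced density matrices are the original ones conjugated by this translate \cite{Le}. Average over translations and let the large box grow. The mean particle number tends to $\rho'\|\chi\|_2^2$. By the IMS formula and $v\ge0$, the limiting mean energy is at most $\|\chi\|_2^2e(\rho')+\rho'\|\nabla\chi\|_2^2$. Hence
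\begin{equation}\label{eq:A2}
E^{\rm c}(x)\le l^2e(x/l^2)+C\rho l\qquad\text{for }x\le3\rho l^2 .
\end{equation}

Let $x=N/k^2=\rho(l+1)^2$. A supporting line of $E^{\rm c}$ at $x$ has nonpositive intercept and slope at most $E^{\rm c}(2x)/x\le3$. By \eqref{eq:A1}, the point $(x,E^{\rm c}(x))$ is a convex combination of two points $(j_\pm,E^{\rm D}(j_\pm))$ with $E^{\rm D}(j_\pm)\le30\rho l^2$. Place $k^2$ separated squares in $\T$, and fill them with $j_-$ or $j_+$ particles in the corresponding proportion, rounding in favour of the larger number. There are then at least $N$ particles, and deleting particles does not raise the energy. By \eqref{eq:A2},
\[
\Eper(v)\le k^2E^{\rm c}(x)+30\rho l^2\le L^2e(\rho)+CNL^{-1/2}.\qedhere
\]
\end{proof}

\section{Calculation of the first two coefficients}\label{app:coeff}

We let $L\to\infty$ with $b=L^{-3q_1}$, as in the proof of Theorem~\ref{thm:main}. Put $\gamma(p)=1-p^2/\omega(p)$ and $\gamma(0)=1$, and let $\check\gamma$ be the corresponding function on $\T$. Then
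\begin{equation}\label{eq:B1}
\omega\gamma=2p^2\wh u,\qquad p\,\wh u\,(1-\gamma)=\tfrac12p\gamma .
\end{equation}
Subscripts denote evaluation at $p_j$, and $\sum'=L^{-4}\sum_{p_1+p_2+p_3=0}$. From \eqref{eq:recursion},
\[
e_1=-\int|\nabla u|^2=\frac1{2L^2}\sum_{p\ne0}(\omega-p^2-\wh w),\qquad\wh u_{3,0}=\frac\Xi{3\Omega},\qquad\Xi=\sum_{i<j}p_i\cdot p_j\,\wh u_i\wh u_j .
\]

\paragraph{A formula for $e_2$.} On kernels in an even number $k$ of variables define
\[
\langle f\rangle=(-h)^{k/2}\sum_{\text{pairings}}\int f\prod_{\{i,j\}}\check\gamma(x_{ij}).
\]
By \eqref{eq:B1}, this functional annihilates \eqref{eq:linear}. Apply $(hL)^{-2}\langle\cdot\rangle$ to the part of $\cQ(U,U)-\Delta U$ of degree four. By \eqref{eq:recursion} and the bound on the constant kernels, the result is $-e_2+o(1)$. On the other hand, $u_{4,0}$ and $u_{2,1}$ drop out. The terms $\cQ(u_{2,0},u_{2,0})$, $2\cQ(u_{3,0},u_{2,0})$ and $\cQ(u_{3,0},u_{3,0})$ contribute, respectively,
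\begin{gather*}
{\sum}'p_2\cdot p_3\,\wh u_2\wh u_3\gamma_1,\\
6{\sum}'\wh u_{3,0}\big(p_1\cdot p_3\gamma_2\gamma_3-\omega_1\gamma_1\gamma_2\big)=-{\sum}'\Omega\,\wh u_{3,0}\Big(\sum_{i<j}\gamma_i\gamma_j-\gamma_1\gamma_2\gamma_3\Big),\\
18{\sum}'p_1^2\,\wh u_{3,0}^2(1-\gamma_2)(1-\gamma_3)=\frac23{\sum}'\frac{\Xi^2}\Omega\prod_j(1-\gamma_j).
\end{gather*}
The equalities follow by symmetrizing and using $p^2=\omega(1-\gamma)$. The first two lines add up to
\[
{\sum}'p_2\cdot p_3\,\wh u_2\wh u_3\big(\gamma_1(1-\gamma_2)(1-\gamma_3)-\gamma_2\gamma_3\big)=-\frac18{\sum}'p_1^2\gamma_1\gamma_2\gamma_3 .
\]
Here we used \eqref{eq:B1}, and the fact that the term with $\gamma_2\gamma_3$ is odd in $p_2$. Therefore
\[
e_2=\frac18\int w\check\gamma^2-{\sum}'\Big[\frac18(\wh w_1-p_1^2\gamma_1)\gamma_2\gamma_3+\frac23\frac{\Xi^2}\Omega\prod_j(1-\gamma_j)\Big]+o(1),
\]
where $\wh w_1$ stands for $\wh w(p_1)$. Uniformly in $b$, the summand is bounded by the integrable function $C(1+\min_j|p_j|)^{-2}(1+\max_j|p_j|)^{-4}$. By dominated convergence the sum tends to $\mathcal I/(128\pi^2)$.

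\paragraph{The logarithmic parts.} Let $g=-\frac1{2\pi}\log|\cdot|*w$ and $b_j=\int wg^j=O(\log^jL)$. The functions
\[
\gamma-\frac{\wh w}{p^2+1},\qquad\frac{\omega-p^2-\wh w}2+\frac{\wh w^2}{4(p^2+1)}
\]
and their gradients are $O((1+|p|)^{-4})$. For $\wh w=1$, their integrals against $\dd p/(2\pi)^2$ equal $(\log2-1)/(4\pi)$ and $(1-2\log2)/(32\pi)$. Passing from sums to integrals costs $O(1/L)$. Replacing $\wh w$ by $1$, and $e^{ipx}$ by $1$ for $|x|\le b$, costs $O(b)$. On $B_{2b}$, the kernel of $(1-\Delta)^{-1}$ on $\T$ is $\frac1{2\pi}(-\log|x|+\log2-\Gamma)+O(1/L)$. Hence $\check\gamma=g+k_0+O(1/L)$ on $B_b$, and
\[
e_1=-\frac{b_1}4+k_1+O(1/L),\qquad e_2=\frac{b_2}8+\frac{k_0b_1}4+k_2+o(1),
\]
where
\[
k_0=\frac{3\log2-2\Gamma-1}{4\pi},\qquad k_1=-\frac1{32\pi}-\frac{k_0}4,\qquad k_2=\frac{k_0^2}8-\frac{\mathcal I}{128\pi^2}.
\]

\paragraph{Change of parameter.} The following identities are between Taylor series at fixed $b$ and $L$. The Born series gives
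\[
\tau:=\frac{4\pi}{\log(1/\wt a)}=h-\frac{b_1}2h^2+\frac{b_2}4h^3+\cdots .
\]
Thus, up to coefficients that vanish in the limit,
\[
\frac h2+e_1h^2+e_2h^3=\frac\tau2+k_1\tau^2+\Big(k_2-\frac{b_1}{32\pi}\Big)\tau^3+\cdots .
\]
The relation between $h$ and $\delta$ is $\delta^{-1}+\log\delta=8\pi/\tau+\log h$, and $\log h=\log\tau+\frac12b_1\tau+\cdots$. With $\varkappa=\log(8\pi)$ this gives
\[
\tau=8\pi\delta\big(1+\varkappa\delta+(\varkappa^2+\varkappa+4\pi b_1)\delta^2+\cdots\big).
\]
Substitute and divide by $4\pi\delta$. The terms with $b_1$ cancel, and
\[
c_1=\varkappa+16\pi k_1,\qquad c_2=\varkappa^2+\varkappa+32\pi\varkappa k_1+128\pi^2k_2=(\varkappa-4\pi k_0)^2-\mathcal I .
\]
This is \eqref{eq:c12}. The value of $c_1$ agrees with \eqref{eq:old}, of which we used only the leading term.

\begin{thebibliography}{99}
\bibitem{Ba} J. Barta, Sur la vibration fondamentale d'une membrane, \emph{C. R. Acad. Sci. Paris} 204 (1937).
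\bibitem{BBCOS} G. Basti, M. Brooks, S. Cenatiempo, A. Olgiati, B. Schlein, The Lee--Huang--Yang energy for a dilute gas of hard spheres: an upper bound, arXiv:2603.13084; Lee--Huang--Yang energy for dilute Bose gases: an upper bound for general potentials, arXiv:2609.25314.
\bibitem{BZ} N. N. Bogoliubov, D. N. Zubarev, The wave function of the lowest state of a system of interacting Bose particles, \emph{Sov. Phys. JETP} 1 (1955).
\bibitem{BPS} L. Bo{\ss}mann, S. Petrat, R. Seiringer, Asymptotic expansion of low-energy excitations for weakly interacting bosons, \emph{Forum Math. Sigma} 9 (2021).
\bibitem{BOSS} M. Brooks, J. Oldenburg, D. Saint Aubin, B. Schlein, Third order upper bound for the ground state energy of the dilute Bose gas, arXiv:2506.04153.
\bibitem{Ca} S. Campanato, Propriet\`a di una famiglia di spazi funzionali, \emph{Ann. Scuola Norm. Sup. Pisa} 18 (1964).
\bibitem{CCS} C. Caraci, S. Cenatiempo, B. Schlein, The excitation spectrum of two-dimensional Bose gases in the Gross--Pitaevskii regime, \emph{Ann. Henri Poincar\'e} 24 (2023).
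\bibitem{COSS} C. Caraci, A. Olgiati, D. Saint Aubin, B. Schlein, Third order corrections to the ground state energy of a Bose gas in the Gross--Pitaevskii regime, \emph{Comm. Math. Phys.} (2025).
\bibitem{CS} A. Yu. Cherny, A. A. Shanenko, Dilute Bose gas in two dimensions: density expansions and the Gross--Pitaevskii equation, \emph{Phys. Rev. E} 64 (2001), 027105.
\bibitem{Fe} E. Feenberg, \emph{Theory of Quantum Fluids}, Academic Press, 1969.
\bibitem{FGJMO} S. Fournais, T. Girardot, L. Junge, L. Morin, M. Olivieri, The ground state energy of a two-dimensional Bose gas, \emph{Comm. Math. Phys.} 405 (2024). Numbering as in arXiv:2206.11100.
\bibitem{FS} S. Fournais, J. P. Solovej, The energy of dilute Bose gases, \emph{Ann. of Math.} 192 (2020); II: The general case, \emph{Invent. Math.} 232 (2023).
\bibitem{HJ} F. Haberberger, L. Junge, A second order upper bound to the free energy of the two dimensional Bose gas, arXiv:2604.10270.
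\bibitem{LP} G. Last, M. Penrose, \emph{Lectures on the Poisson Process}, Cambridge University Press, 2017.
\bibitem{Le} M. Lewin, Geometric methods for nonlinear many-body quantum systems, \emph{J. Funct. Anal.} 260 (2011).
\bibitem{LY} E. H. Lieb, J. Yngvason, The ground state energy of a dilute two-dimensional Bose gas, \emph{J. Stat. Phys.} 103 (2001).
\bibitem{MC} C. Mora, Y. Castin, Ground state energy of the two-dimensional weakly interacting Bose gas: first correction beyond Bogoliubov theory, \emph{Phys. Rev. Lett.} 102 (2009), 180404.
\bibitem{Pa} V. Pastukhov, Ground-state properties of a dilute two-dimensional Bose gas, arXiv:1803.05242.
\bibitem{Ru} D. Ruelle, \emph{Statistical Mechanics: Rigorous Results}, Benjamin, 1969.
\bibitem{Sch} M. Schick, Two-dimensional system of hard-core bosons, \emph{Phys. Rev. A} 3 (1971), 1067.
\bibitem{YY} H.-T. Yau, J. Yin, The second order upper bound for the ground energy of a Bose gas, \emph{J. Stat. Phys.} 136 (2009).
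\end{thebibliography}
\end{document}
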